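\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Proj}{\mathbf P}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\Was}{\mathsf W}
\newcommand{\bk}{\bar\kappa}
\newcommand{\Info}{\mathcal I}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\TV}{TV}

\title[Polynomial Gap Growth]{Polynomial Gap Growth for Lyapunov Exponents of Zariski Dense Matrix Products}
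\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the theorem of Guivarc'h--Raugi and Gol'dsheid--Margulis on simplicity of the Lyapunov spectrum. If independent random matrices stay on average $\delta$ away from every algebraic hypersurface of a certain fixed degree, then every gap between consecutive Lyapunov exponents of their product is at least $\delta^C$. The degree and the exponent $C$ depend only on the dimension. The laws may change with time, and they may be finitely supported. The result extends to real semisimple groups. It gives a \L ojasiewicz inequality and a height bound for the Lyapunov gaps of finitely supported measures, and polynomial gaps for the Anderson--Bernoulli model on a strip with an arbitrary bounded background potential.
\end{abstract}

\maketitle

\section{Introduction}

Let $g_1,g_2,\ldots$ be independent random matrices in $GL_d(\RR)$, and write $s_1\ge\dots\ge s_d$ for singular values. We ask how fast the ratios $s_j/s_{j+1}$ of the product $g_n\cdots g_1$ grow. For identically distributed matrices, the classical theorem of Guivarc'h and Raugi \cite{GR} and Gol'dsheid and Margulis \cite{GM} says that all of them grow exponentially, provided the support generates a Zariski dense semigroup. That theorem comes with no rate.

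Rates are known for noise with a density. Atnip, Froyland, Gonz\'alez-Tokman and Quas \cite{AFGQ} considered $g_n=A_n+\ep\Xi_n$, where $\|A_n\|\le1$ and $\Xi_n$ has independent uniform entries. They found a lower bound on the gaps that does not depend on $(A_n)$, of the form $\exp(-\ep^{-C})$ when $d\le3$. Bednarski, DeWitt and Quas \cite{BDQ} obtained the correct order $\ep^2$ for absolutely continuous additive noise. Drogin \cite{Drogin} bounded the gaps in terms of the derivatives of the density of the law, and pointed to discrete laws as a difficult case that this bound cannot reach.

Here we bound the gaps under a quantitative version of Zariski density alone. Write $\cond(g)=\|g\|\,\|g^{-1}\|$. For $0<\delta\le\frac12$, call a probability measure $\mu$ on $GL_d(\RR)$ \emph{$(D,\delta)$-dense} if
$$
\int(\log\cond g)^2\,d\mu\le\frac1\delta
\quad\text{and}\quad
\int_{\cond g\le1/\delta}\big|Q(g/\|g\|)\big|\,d\mu\ge\delta\max_{\|M\|\le1}|Q(M)|
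$$
for every homogeneous polynomial $Q$ of degree $D$ in the matrix entries.

\begin{mainthm}\label{mt:GL}
For each $d\ge2$ there are $D$ and $C$ with the following property. Let $g_1,g_2,\ldots$ be independent, with $(D,\delta)$-dense laws on $GL_d(\RR)$. Then for all $1\le j<d$ and $n\ge1$,
$$
\EE\log\frac{s_j(g_n\cdots g_1)}{s_{j+1}(g_n\cdots g_1)}\ge\delta^Cn-1,
$$
and almost surely
$$
\liminf_{n\to\infty}\frac1n\log\frac{s_j(g_n\cdots g_1)}{s_{j+1}(g_n\cdots g_1)}\ge\delta^C.
$$
\end{mainthm}

The hypothesis involves only a finite-dimensional space of test functions. A law with few atoms fails it for trivial reasons, but consecutive factors may be grouped together. Lemma \ref{lem:growth} shows that for a Zariski dense law, a number of factors depending only on $d$ is enough.

Theorem \ref{mt:GL} is a special case of a statement about semisimple groups. Let $G\subset SL_d(\RR)$ be the group of real points of a non-trivial connected semisimple algebraic group with no compact factors. After a conjugation we may assume that $G$ is closed under transposition \cite{Mostow}. Let $\kappa$ be its Cartan projection and $\Delta$ its set of simple restricted roots. For $G=SL_d(\RR)$, the numbers $\alpha(\kappa(g))$, $\alpha\in\Delta$, are the logarithms of the ratios $s_j(g)/s_{j+1}(g)$.

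Let $\mathcal P_D$ be the space of functions on $G$ that are polynomials of degree at most $D$ in the entries, with the norm $\|Q\|=\sup\{|Q(g)|\colon g\in G,\ \|g\|\le2\}$. A probability measure $\mu$ on $G$ is \emph{$(D,\delta)$-dense in $G$} if
\begin{align}
&\int(\log\|g\|)^2\,d\mu\le\frac1\delta,\label{eq:moment}\\
&\int_{\|g\|\le1/\delta}|Q(g)|\,d\mu\ge\delta\|Q\|\quad\text{for all }Q\in\mathcal P_D.\label{eq:dense}
\end{align}

\begin{mainthm}\label{mt:G}
There are $D$ and $C$, depending only on $G$, with the following property. Let $g_1,g_2,\ldots$ be independent, with laws that are $(D,\delta)$-dense in $G$. Then for all $\alpha\in\Delta$ and $n\ge1$,
$$
\EE\,\alpha\big(\kappa(g_n\cdots g_1)\big)\ge\delta^Cn-1,
\qquad
\liminf_{n\to\infty}\frac1n\,\alpha\big(\kappa(g_n\cdots g_1)\big)\ge\delta^C\ \text{ a.s.}
$$
\end{mainthm}

For identically distributed factors, write $\lambda=\lim\frac1n\EE\kappa(g_n\cdots g_1)$ for the Lyapunov vector. In the finitely supported case we obtain the following.

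\begin{mainthm}\label{mt:finite}
Let $\mu$ be supported on $a_1,\ldots,a_r\in G$, with each weight at least $p$. Suppose that these matrices generate a Zariski dense semigroup. Let $\alpha\in\Delta$.
\begin{enumerate}
\item Let $\mathcal Z\subset G^r$ be the set of tuples that do not generate a Zariski dense semigroup. If $\|a_i\|\le R$ for all $i$, then
$$\alpha(\lambda)\ge c\,\big(p\dist((a_1,\ldots,a_r),\mathcal Z)\big)^C,$$
where $c,C>0$ depend only on $G$, $r$ and $R$.
\item If all entries of the $a_i$ are rational, with numerators and denominators bounded in absolute value by $H\ge2$, then $\alpha(\lambda)\ge(p/H)^C$, where $C$ depends only on $G$.
\end{enumerate}
\end{mainthm}

Our last theorem is a universal gap in the sense of \cite{AFGQ}, for noise that may be discrete and that touches only a few matrix entries. Consider the Schr\"odinger operator on the strip $\ZZ\times\{1,\ldots,L\}$ with potential $v+\ep\xi$. Here $v$ is deterministic and the $\xi(n,i)$ are i.i.d., bounded and non-constant. At energy $E$, its transfer matrices are
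$$
T_n=\begin{pmatrix}E-\Gamma-V_n&-I\\ I&0\end{pmatrix}\in Sp(2L,\RR),
$$
where $\Gamma$ is the adjacency matrix of the path $\{1,\ldots,L\}$ and $V_n$ is the diagonal matrix of the potential on the $n$th slice.

\begin{mainthm}\label{mt:strip}
Given $L$, $R$ and the law of $\xi$, there are $c,C>0$ such that, whenever $|E|\le R$, $\sup|v|\le R$, $0<\ep\le1$ and $1\le j<2L$,
$$
\liminf_{n\to\infty}\frac1n\log\frac{s_j(T_n\cdots T_1)}{s_{j+1}(T_n\cdots T_1)}\ge c\,\ep^C\quad\text{a.s.}
$$
In particular, the smallest non-negative Lyapunov exponent is at least $c\,\ep^C/2$.
\end{mainthm}

A power of $\delta$ is the best kind of bound one can have. The model of \cite{AFGQ} is $(D,c\,\ep^{D+2})$-dense (see \S\ref{S:additive}), and for $A_n=I$ its gaps are $O(\ep)$. On the other hand, our constants $D$ and $C$ are very large and we have not tried to reduce them. Where the bounds of \cite{BDQ} and \cite{Drogin} apply, they are sharper than ours. We say nothing about the conjecture in \cite{AFGQ,BQ} that the identity sequence minimizes the gaps.

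\subsection{Context}

Furstenberg \cite{Furstenberg} proved positivity of the top exponent. For that exponent a quantitative theory is available, through the norm of an averaging operator on $L^2$. Shubin, Vakilian and Wolff \cite{SVW} used it for the one-dimensional Anderson--Bernoulli model. Non-stationary versions of Furstenberg's theorem are due to Goldsheid \cite{Goldsheid} and to Gorodetski and Kleptsyn \cite{GK}.

The inner gaps are harder. The classical proof of simplicity, presented in \cite{BenoistQuint}, finds a proximal element in the semigroup and then uses martingale convergence. Neither step gives a rate. Lessa \cite{Lessa} bounded each gap from below by a conditional entropy on the flag manifold, and this is the starting point of \cite{BDQ} and \cite{Drogin}. For a discrete law, however, the incomplete flag on which one conditions may determine the whole past, and then that entropy is zero. We know of no earlier polynomial bound on the inner gaps for general Zariski dense laws.

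For strips, simplicity in the i.i.d.\ case goes back to \cite{GM}. Schulz-Baldes \cite{SB} found small-disorder asymptotics for $v=0$ away from exceptional energies, and Bourgain \cite{Bourgain} gave a lower bound for potentials with a bounded density. Theorem \ref{mt:strip} needs no density and excludes no energy, but it does not track the dependence on $L$.

Several of our tools are adapted from earlier work. The division into blocks joined by transition matrices, and the role of a gluing lemma, follow \cite{AFGQ}. Lemma \ref{lem:furst} makes effective Furstenberg's lemma on stabilizers of measures, using the balanced position of Tyler \cite{Tyler}. Lemma \ref{lem:points} is a variant of the energy method of Gorodetski, Kleptsyn and Monakov \cite{GKM}. Bounding exponents by information conditioned on the future is an idea of Ledrappier \cite{Ledrappier}; see also \cite{LL}. Lemma \ref{lem:growth} is a linear form of escape from subvarieties \cite{EMO}.

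\section{Preliminaries and Notation}

In this section and the next, $c$ and $C$ denote positive constants that depend only on $G$ and may change from line to line. Since $\delta\le\frac12$, constant factors can be absorbed into powers of $\delta$.

Let $V$ be a Euclidean space and $\Proj(V)$ its projective space. Write $\pi_U$ for the orthogonal projection onto a subspace $U$. If the line $x$ is spanned by the unit vector $v$, put
$$
\dd(x,U)=|\pi_{U^\perp}v|,\qquad U(\tau)=\{x\in\Proj(V)\colon\dd(x,U)\le\tau\}.
$$
Thus $\{0\}(\tau)$ is empty for $\tau<1$. For subspaces of equal dimension, $\dd(U,U')=\max_{x\subset U}\dd(x,U')=\|\pi_U-\pi_{U'}\|$. This is a metric of diameter at most $1$, and it is unchanged by passing to orthogonal complements. For invertible $h$,
\begin{equation}\label{eq:lip}
\dd(hx,hU)\le\cond(h)\,\dd(x,U).
\end{equation}
For probability measures on $\Proj(V)$, let $\Was(\theta,\theta')$ be the supremum of $\int\psi\,d\theta-\int\psi\,d\theta'$ over $1$-Lipschitz functions $\psi$. It is at most the total variation distance $\TV(\theta,\theta')$. We write $h\theta$ for the image of $\theta$ under $h$.

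\begin{lemma}\label{lem:two}
Let $0<\tau\le1$. If $U$ and $U'$ have dimension $s\ge1$ and $\dd(U,U')\ge\sqrt\tau$, then $U(\tau)\cap U'(\tau)\subset U''(3\sqrt\tau)$ for some subspace $U''$ of dimension $s-1$.
\end{lemma}

\begin{proof}
Let $u\in U$ be a top singular vector of $\pi_{U'^\perp}|_U$, and let $U''=U\cap u^\perp$. Let $v$ be a unit vector spanning a line in the intersection, and let $w=\pi_Uv$. Then $|v-w|\le\tau$ and $\sqrt\tau\,|\langle w,u\rangle|\le|\pi_{U'^\perp}w|\le2\tau$. So $v$ is within $\tau+2\sqrt\tau$ of $U''$.
\end{proof}

We use the following standard facts; see \cite[Chapter 6]{BenoistQuint}. Let $K=G\cap O(d)$, and let $\mathfrak a$ be a Cartan subspace of symmetric matrices, with closed positive chamber $\mathfrak a^+$. Each $g\in G$ has Cartan and Iwasawa decompositions
$$
g=k_1\exp(\kappa(g))\,k_2=k\exp(\sigma(g))\,u,
$$
with $k,k_1,k_2\in K$, $\kappa(g)\in\mathfrak a^+$, $\sigma(g)\in\mathfrak a$, and $u$ in the unipotent group of the positive roots. We have $\kappa(g^T)=\kappa(g)$. Every algebraic representation $\rho$ has an inner product for which $\rho(g^T)=\rho(g)^T$. Its weight spaces are then orthogonal, and $\|\rho(g)^{\pm1}\|\le\|g\|^C$ with $C$ depending on $\rho$. We write $gv$ for $\rho(g)v$ when $\rho$ is understood. Since $G$ is Zariski connected, a product of non-zero polynomial functions on $G$ is non-zero.

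For each $\alpha\in\Delta$ there is an irreducible representation $(\rho_\alpha,V_\alpha)$, due to Tits, with these properties.
\begin{itemize}
\item The space of its highest weight $\chi_\alpha$ is a line, spanned by a unit vector $e_\alpha$.
\item Every weight is $\chi_\alpha$ minus a non-negative integer combination of simple roots, and $\chi_\alpha-\alpha$ is a weight.
\item The forms $\chi_\alpha$, $\alpha\in\Delta$, are a basis of $\mathfrak a^*$, and
\begin{equation}\label{eq:chi}
\log\|\rho_\alpha(g)\|=\chi_\alpha(\kappa(g)),\qquad\log|\rho_\alpha(g)e_\alpha|=\chi_\alpha(\sigma(g)).
\end{equation}
\end{itemize}
For $\alpha\in\Theta\subset\Delta$, let $V_\alpha^\Theta$ be the sum of the weight spaces of $V_\alpha$ whose weight differs from $\chi_\alpha$ by a combination of roots in $\Theta$. It has dimension at least $2$, and it is preserved by the factor $\exp(\sigma(g))u$ above.

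Fix an orthogonal decomposition of each exterior power $\bigwedge^sV_\alpha$ into irreducible representations. A \emph{corner map} is a map $h$ from $G$ to the endomorphisms of a space $V'$, of one of two kinds:
\begin{enumerate}
\item[(a)] $(h,V')$ is a non-trivial summand in one of these decompositions;
\item[(b)] $V'=V_\alpha^\Theta$ and $h(g)=\pi_{V'}\rho_\alpha(g)|_{V'}$.
\end{enumerate}
There are finitely many corner maps. Each is polynomial and sends the identity to the identity.

The degree $D$ will be fixed in Proposition \ref{prop:move}, and we abbreviate ``$(D,\delta)$-dense in $G$'' to ``$\delta$-dense''. Conditions \eqref{eq:moment} and \eqref{eq:dense} are preserved by $g\mapsto g^T$ and by $g\mapsto k_1gk_2$ for $k_1,k_2\in K$. Taking $Q=1$ in \eqref{eq:dense} gives $\mu(\|g\|\le1/\delta)\ge\delta$.

\section{General Strategy}

In \S\ref{S:move} we show that a $\delta$-dense law moves every measure on projective space by a polynomial amount. In \S\ref{S:noncon} we deduce that products avoid neighbourhoods of hyperplanes. In \S\ref{S:glue} this yields a gluing lemma: the expected Cartan projection is additive up to a polynomial error.

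The growth comes from \S\ref{S:info}. Suppose the gaps at the roots outside a set $\Theta$ are already large on a block. The block then squeezes almost every vector close to a copy of $V_\alpha^\Theta$, and the next matrix acts there through a corner map. By \S\ref{S:move}, this matrix leaves a polynomial amount of information in the final direction of the vector. The total information is bounded by the gaps at the roots in $\Theta$, so one of these must grow. The gain occurs on every such block, whereas in \cite{AFGQ} it occurs only when a rare target is hit. In \S\ref{S:book} we repeat the argument until every root has been treated.

\subsection{Almost Invariant Measures}\label{S:move}

For $m\ge2$ put $a_{m-1}=1/(4m)$, $a_{s-1}=a_s^2/100$ and $M=\lceil4/a_1\rceil$. Let $\mathcal Q_m$ consist of the following non-negative homogeneous polynomials in an $m\times m$ matrix $h$, where $\|\cdot\|_F$ is the Frobenius norm:
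$$
Q_U(h)=\prod_{i=1}^M\|\pi_{U^\perp}h^i\pi_U\|_F^2,
\qquad
Q_S(h)=\|h^TSh\|_F^2-\langle h^TSh,S\rangle^2.
$$
Here $U$ ranges over the non-zero proper subspaces, and $S$ over the positive semi-definite matrices with $\|S\|_F=1$. The family $\mathcal Q_m$ is compact. Note that $Q_S(h)$ is the squared distance from $h^TSh$ to $\RR S$.

\begin{lemma}\label{lem:furst}
There is $C=C(m)$ with the following property. For every probability measure $\theta$ on $\Proj(\RR^m)$ and every $0<\epsilon<1$, there is $Q\in\mathcal Q_m$ such that
$$
Q(h)\le b^C\epsilon^{1/C}\quad\text{whenever }b\ge2,\ \|h^{\pm1}\|\le b\text{ and }\Was(h\theta,\theta)\le\epsilon.
$$
\end{lemma}

\begin{proof}
In this proof constants depend only on $m$. Let $\tau_{m-1}=\epsilon^{c_0}$ and $\tau_{s-1}=\tau_s^{1/4}$, where $c_0\le\frac14$ is chosen in Case 2. We may assume $b\le\epsilon^{-1/C_0}$ for a large constant $C_0$, since otherwise the conclusion follows from $Q(h)\le b^C$.

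\textsl{Case 1: for some $1\le s<m$, a subspace $U$ of dimension $s$ has $\theta(U(\tau_s))\ge a_s$.} Take $s$ minimal, and let $M_s=\lceil4/a_s\rceil\le M$ and $\tau=2b^{2M}\tau_s$. For $i\le M$ we have $\Was(h^i\theta,\theta)\le b^C\epsilon$. By \eqref{eq:lip}, the measure $h^i\theta$ gives mass at least $a_s$ to $(h^iU)(\tau/2)$. Hence
$$
\theta\big((h^iU)(\tau)\big)\ge a_s-b^C\epsilon/\tau_s\ge a_s/2.
$$
Suppose that the subspaces $h^iU$, $1\le i\le M_s$, are pairwise at distance at least $\sqrt\tau$. Since $3\sqrt\tau\le\tau_{s-1}<1$, Lemma \ref{lem:two} and the minimality of $s$ show that any two of the sets $(h^iU)(\tau)$ meet in measure at most $a_{s-1}$. Their union then has measure at least $M_sa_s/2-M_s^2a_{s-1}/2\ge2-\frac18$, which is impossible. So two of the subspaces are within $\sqrt\tau$. This gives $\dd(h^lU,U)\le b^C\sqrt\tau$ for some $1\le l\le M$, and therefore $Q_U(h)\le b^C\tau_s$.

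\textsl{Case 2: otherwise.} With $\tau=\tau_{m-1}$, every hyperplane $U$ has $\theta(U(\tau))\le1/(4m)$. For $x\in GL_m(\RR)$ let
$$
f_\theta(x)=\int\log\frac{|xv|}{|v|}\,d\theta([v])-\frac1m\log|\det x|.
$$
This is invariant under scaling, and $f_\theta(yx)=f_{x\theta}(y)+f_\theta(x)$. Suppose $\|x\|=1$. Then $|xv|\ge\tau|v|$ off a set of measure $1/(4m)$, while $|xv|\ge s_m(x)|v|$ everywhere and $|\det x|\le s_m(x)$. Thus
$$
f_\theta(x)\ge\log\tau+\tfrac1{2m}\log\cond(x).
$$
As $f_\theta(I)=0$, the minimum is attained at some $x$ with $\|x\|=1$ and $\cond(x)\le\tau^{-2m}$.

Put $\theta'=x\theta$ and $h'=xhx^{-1}$. Then $f_{\theta'}\ge0=f_{\theta'}(I)$. Differentiating at $I$ gives $\int\pi_\ell\,d\theta'(\ell)=I/m$. Also $\theta'(U(\tau^{2m+1}))\le1/(4m)$ for every hyperplane $U$. Let $e^{X_1}\ge\dots\ge e^{X_m}$ be the eigenvalues of $h'^Th'$, and let $w_i$ be the squared coordinates of a unit vector in a corresponding orthonormal eigenbasis. Each $w_i$ has $\theta'$-mean $1/m$, so
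$$
2f_{\theta'}(h')=\int\Big(\log\sum_iw_ie^{X_i}-\sum_iw_iX_i\Big)\,d\theta'.
$$
Since $e^y-1-y\ge\frac13\min(1,y^2)$, the integrand is at least $c\min(w_1,w_m)\min(1,X_1-X_m)^2$. Both $w_1$ and $w_m$ exceed $\tau^{4m+2}$ on a set of measure at least $\frac12$. Hence
$$
f_{\theta'}(h')\ge c\,\tau^{4m+2}\min(1,X_1-X_m)^2.
$$
In the other direction, $\Was(h'\theta',\theta')\le\tau^{-2m}\epsilon$, and the integrand defining $f_{\theta'}(h'^{-1})$ is $(b/\tau)^C$-Lipschitz. So
$$
f_{\theta'}(h')=-f_{h'\theta'}(h'^{-1})\le-f_{\theta'}(h'^{-1})+(b/\tau)^C\epsilon\le(b/\tau)^C\epsilon.
$$
These constants do not depend on $c_0$. For $c_0$ small and then $C_0$ large, we conclude that $(X_1-X_m)^2\le(b/\tau)^C\epsilon<1$. So $h'^Th'$ is within $(b/\tau)^C\sqrt\epsilon$ of a scalar matrix. With $S=x^Tx/\|x^Tx\|_F$, this gives $Q_S(h)\le(b/\tau)^C\epsilon\le b^C\sqrt\epsilon$, again for $c_0$ small.
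\end{proof}

\begin{proposition}\label{prop:move}
There are $D$ and $C$ with the following property. Let $h$ be a corner map and $\theta$ a probability measure on $\Proj(V')$. Let $g,g'$ be independent, with a common law satisfying \eqref{eq:dense}. Then, with probability at least $\delta^C$,
$$
\|g\|,\|g'\|\le\delta^{-1},\qquad\|h(g)^{-1}\|,\|h(g')^{-1}\|\le\delta^{-C},\qquad\Was\big(h(g)\theta,h(g')\theta\big)\ge\delta^C.
$$
\end{proposition}

\begin{proof}
Let $m=\dim V'$. We first check that $Q\circ h$ is not identically zero for any $Q\in\mathcal Q_m$.

Suppose $h$ is of kind (a). If $Q_U\circ h=0$, then one factor of the product vanishes identically. So for some $i$, the subspace $U$ is preserved by $h(\exp iX)$ for every $X$ in the Lie algebra, which contradicts irreducibility. If $Q_S\circ h=0$, then $\ker S$ is invariant, so $S$ is definite and $h(G)$ is conformal with respect to $S$. But $G$ has no compact factors, so $h$ has two distinct weights, a contradiction.

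Suppose $h$ is of kind (b). For $H$ in the interior of $\mathfrak a^+$, the maps $\rho_\alpha(\exp tH)$ converge after rescaling to $e_\alpha e_\alpha^T$ as $t\to\infty$. If $Q\circ h=0$, it follows by homogeneity that $Q(xy^T)=0$ for all $x,y\in\pi_{V'}\rho_\alpha(G)e_\alpha$. This set spans $V'$. As $G$ is Zariski connected, it is not covered by finitely many proper subspaces. For $Q_U$, choose $x\notin U$, and then $y\notin U^\perp\cup x^\perp$. For $Q_S$, choose $x\notin\ker S$, and $y\ne0$ such that $yy^T\notin\RR S$. In both cases $Q(xy^T)\ne0$, a contradiction.

Now define
$$
\tilde Q(g,g')=\det h(g)\,\det h(g')\;Q\big(\adj(h(g))\,h(g')\big).
$$
Let $D$ bound the degree of all these polynomials in each variable. Taking $g$ to be the identity shows that $\tilde Q\ne0$. By compactness of $\mathcal Q_m$, the supremum of $|\tilde Q|$ over $\|g\|,\|g'\|\le2$ is at least $c$. Applying \eqref{eq:dense} in each variable,
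$$
\EE\big[|\tilde Q(g,g')|;\ \|g\|,\|g'\|\le1/\delta\big]\ge c\,\delta^2.
$$
On the event in this expectation, each of the three factors of $\tilde Q$ is at most $\delta^{-C}$ in absolute value. So with probability at least $\delta^C$, that event occurs and each factor is at least $\delta^C$ in absolute value. In that case $\|h(g)^{-1}\|,\|h(g')^{-1}\|\le\delta^{-C}$ and $Q(h(g)^{-1}h(g'))\ge\delta^C$.

These constants are uniform in $Q$. Apply the estimate to the polynomial given by Lemma \ref{lem:furst} for $\theta$ and $\epsilon=\delta^{C_1}$. If $C_1$ is large, the lemma forces $\Was(h(g)^{-1}h(g')\theta,\theta)>\epsilon$. Then \eqref{eq:lip} gives $\Was(h(g')\theta,h(g)\theta)\ge\delta^C\epsilon$.
\end{proof}

\subsection{Non-Concentration}\label{S:noncon}

Call a random element of $G$ \emph{tame} if its norm is at most $1/\delta$ and its law satisfies \eqref{eq:dense}. In this subsection $\Pi$ is a product of independent factors $g_i$, each either tame or non-random. Put $b_i=\max(\|g_i\|,1/\delta)$ and $b(\Pi)=\prod_ib_i$. These numbers are not random.

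\begin{lemma}\label{lem:points}
Let $V'$ be a representation of kind \textup{(a)} and let $x\in\Proj(V')$. Suppose $\Pi$ has $t\ge1$ tame factors, and let $\Pi'$ be an independent copy of $\Pi$. Then
$$
\PP\big(\dd(\Pi x,\Pi'x)\le b(\Pi)^{-C}\big)\le Ce^{-\delta^Ct}.
$$
\end{lemma}

\begin{proof}
The map $x\mapsto\pi_x/\sqrt2$ embeds $\Proj(V')$ isometrically in the space of matrices with the Frobenius norm. Let $\omega_r$ be the volume of a ball of radius $r$ in that space. For a probability measure $\nu$ on $\Proj(V')$, put $F_{\nu,r}(z)=\nu(B(z,r))/\sqrt{\omega_r}$ and
$$
\mathcal E_r(\nu)=\|F_{\nu,r}\|_2^2=\iint\phi\big(\dd(x,y)/r\big)\,d\nu(x)\,d\nu(y).
$$
Here $\phi(s)$ is the relative volume of the intersection of two unit balls whose centres are $s$ apart. It is non-increasing, with $\phi(0)=1$ and $\phi(1)>0$.

Let $\eta=\delta^{C_1}$ with $C_1$ large, and let $r\le\eta$. Let $g$ be the $i$th factor, and put $r'=rb_i^{-C}$, where $b_i^C$ bounds the condition number of $g$ on $V'$. By \eqref{eq:lip},
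\begin{equation}\label{eq:mono}
\phi\big(\dd(gx,gy)/r'\big)\le\phi\big(\dd(x,y)/r\big).
\end{equation}
So $\mathcal E_{r'}(g\nu)\le\mathcal E_r(\nu)$. We claim that if $g$ is tame, then
\begin{equation}\label{eq:energy}
\mathcal E_{r'}(\EE\,g\nu)\le(1-\eta)\,\mathcal E_r(\nu).
\end{equation}

Write $\mathcal E=\mathcal E_r(\nu)$. Let $\theta$ be the first marginal of $\mathcal E^{-1}\phi(\dd/r)\,\nu\otimes\nu$; it is a probability measure. Let $\theta_g$ be the first marginal of $\mathcal E^{-1}\phi(\dd/r')\,g\nu\otimes g\nu$, and let $F_g=F_{g\nu,r'}/\sqrt{\mathcal E}$. By \eqref{eq:mono} we have $\theta_g\le g\theta$, and the mass of $\theta_g$ is $\|F_g\|_2^2\le1$.

The measures $\theta_g$ and $F_g^2\,dz$ are the $x$- and $z$-marginals of the measure
$$
(\mathcal E\omega_{r'})^{-1}\,\mathbf 1\{x,y\in B(z,r')\}\,d(g\nu)(x)\,d(g\nu)(y)\,dz.
$$
Hence, for a $1$-Lipschitz function $\psi$ with $|\psi|\le1$ on the ambient space, $\int\psi\,d(g\theta)$ and $\int\psi F_g^2\,dz$ differ by at most $1-\|F_g\|_2^2+\eta$. For an independent copy $g'$ of $g$, it follows that
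$$
\Was(g\theta,g'\theta)\le2\eta+(1-\|F_g\|_2^2)+(1-\|F_{g'}\|_2^2)+2\|F_g-F_{g'}\|_2.
$$
If \eqref{eq:energy} fails, then
$$
\EE(1-\|F_g\|_2^2)+\tfrac12\EE\|F_g-F_{g'}\|_2^2=1-\|\EE F_g\|_2^2<\eta,
$$
and so $\EE\,\Was(g\theta,g'\theta)\le8\sqrt\eta$. For $C_1$ large this contradicts Proposition \ref{prop:move}. The claim follows.

Start from the point mass at $x$ and the scale $\eta$, and apply the factors one at a time. The law of $\Pi x$ has energy at most $(1-\eta)^t$ at scale $r=\eta\,b(\Pi)^{-C}$. That energy is at least $\phi(1)\,\PP(\dd(\Pi x,\Pi'x)\le r)$. Finally $\eta\ge b(\Pi)^{-C_1}$.
\end{proof}

\begin{proposition}\label{prop:hyper}
Let $x\in\Proj(V_\alpha)$ and let $U\subset V_\alpha$ be a hyperplane. If $\Pi$ has $t$ tame factors, then
$$
\PP\big(\Pi x\in U(b(\Pi)^{-C})\big)\le Ce^{-\delta^Ct}.
$$
\end{proposition}

\begin{proof}
Let $N=\dim V_\alpha$. We may assume $t\ge N$; put $k=\lfloor t/N\rfloor$. Let $\eta$ be the rate $\delta^C$ in Lemma \ref{lem:points}. We prove by induction on $1\le s<N$ that there is a constant $C_s$ such that
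\begin{equation}\label{eq:ind}
\PP\big(\Pi x\in U(b(\Pi)^{-C_s})\big)\le C_se^{-\eta k/2^s}
\end{equation}
whenever $\dim U=s$ and $\Pi$ has at least $sk$ tame factors.

Write $\Pi=\Pi_2\Pi_1$, where $\Pi_2$ has $k$ tame factors, and let $\Pi_2'$ be an independent copy of $\Pi_2$. Put $b=b(\Pi)$ and $\tau=b^{C-C_s}$, where $b^C$ bounds the condition number of $\Pi_2$ on $V_\alpha$. By \eqref{eq:lip} and the Cauchy--Schwarz inequality in $\Pi_1$, the square of the left side of \eqref{eq:ind} is at most
$$
\PP\big(\Pi_1x\in(\Pi_2^{-1}U)(\tau)\cap(\Pi_2'^{-1}U)(\tau)\big).
$$
Take $C_s$ large. By Lemma \ref{lem:two}, pairs with $\dd(\Pi_2^{-1}U,\Pi_2'^{-1}U)\ge\sqrt\tau$ contribute nothing if $s=1$. If $s>1$, they contribute at most $C_{s-1}e^{-\eta k/2^{s-1}}$, by the induction hypothesis for $\Pi_1$.

For the remaining pairs, pass to orthogonal complements to get $\dd(\Pi_2^TU^\perp,\Pi_2'^TU^\perp)<\sqrt\tau$. Let $u\in\bigwedge^{N-s}V_\alpha$ be a unit vector representing $U^\perp$. No such vector is $G$-invariant, because $V_\alpha$ is irreducible. By compactness of the Grassmannian, $u$ has a component $u'$ of norm at least $c$ in some summand $V'$ of kind (a). The components of $\Pi_2^Tu$ and $\Pi_2'^Tu$ in $V'$ have relative size at least $b^{-C}$. Therefore
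$$
\dd\big([\Pi_2^Tu'],[\Pi_2'^Tu']\big)\le b^C\sqrt\tau.
$$
For $C_s$ large, Lemma \ref{lem:points} applied to $\Pi_2^T$ bounds the probability of this by $Ce^{-\eta k}$. Taking square roots gives \eqref{eq:ind}.
\end{proof}

\subsection{Gluing Lemma}\label{S:glue}

From now on $g_1,g_2,\ldots$ are independent and $\delta$-dense. For an interval $J=\{i,\ldots,j\}$, write
$$g_J=g_j\cdots g_i,\qquad\bk(J)=\EE\,\kappa(g_J)\in\mathfrak a^+.$$

\begin{lemma}\label{lem:glue}
There is a number $B$ with $1\le B\le\delta^{-C}$ such that the following hold for all $\alpha\in\Delta$ and all intervals $J$.
\begin{enumerate}
\item For every unit vector $v\in V_\alpha$, $\EE\log\big(\|\rho_\alpha(g_J)\|/|g_Jv|\big)\le B$.
\item $|\EE\,\sigma(g_J^T)-\bk(J)|\le B$.
\item If $J'$ is adjacent to $J$, then $\big|\alpha\big(\bk(J\cup J')-\bk(J)-\bk(J')\big)\big|\le B$.
\item $\EE\,\big|\alpha\big(\kappa(g_J)-\bk(J)\big)\big|^2\le B^2|J|$.
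\end{enumerate}
\end{lemma}

\begin{proof}
Take $J=\{1,\ldots,n\}$. Let $X\ge0$ be the logarithm in (1), and put $b_i=\max(\|g_i\|,1/\delta)$ and $S_k=\sum_{i\le k}\log b_i$. We always have $X\le CS_n$.

For $k<n$, split $g_J=\Pi_2\Pi_1$, where $\Pi_1=g_k\cdots g_1$. Let $U$ be the hyperplane orthogonal to a top right singular vector of $\rho_\alpha(\Pi_2)$. Then
$$
|g_Jv|\ge\|\rho_\alpha(\Pi_2)\|\,|\Pi_1v|\,\dd([\Pi_1v],U),
$$
so that $X\le CS_k-\log\dd([\Pi_1v],U)$. Condition on $\Pi_2$, on the set of $i\le k$ with $\|g_i\|>1/\delta$, and on the values of these $g_i$. The remaining factors of $\Pi_1$ are then independent and tame. By Chernoff's bound there are at least $\delta k/2$ of them, except with probability $e^{-\delta k/8}$. Proposition \ref{prop:hyper} now gives
$$
\PP(X>C_1S_k)\le Ce^{-\delta^Ck}
$$
for a suitable constant $C_1$. Let $k_*\le n$ be the first $k\ge1$ with $X\le C_1S_k$. By the Cauchy--Schwarz inequality and \eqref{eq:moment},
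$$
\EE X\le C_1\sum_{i\le n}\big(\EE\log^2b_i\big)^{1/2}\,\PP(k_*\ge i)^{1/2}\le\delta^{-C}.
$$
This proves (1). We may enlarge $B$ in the rest of the proof. Part (2) follows from \eqref{eq:chi} and from (1) for the transposed product with $v=e_\alpha$.

Apply (1) to the image of a top singular vector of a fixed $R\in G$, and use submultiplicativity for the other inequality. This gives
\begin{equation}\label{eq:glue}
0\le\chi_\alpha\big(\bk(J)+\kappa(R)\big)-\EE\,\chi_\alpha\big(\kappa(g_JR)\big)\le\delta^{-C}.
\end{equation}
Taking for $R$ the product over the preceding interval proves (3), because the $\chi_\alpha$ are a basis of $\mathfrak a^*$.

For (4), let $M_i$ be the conditional expectation of $\chi_\alpha(\kappa(g_J))$ given $g_1,\ldots,g_i$. By \eqref{eq:glue}, it is within $\delta^{-C}$ of $\chi_\alpha\big(\kappa(g_i\cdots g_1)+\bk(\{i+1,\ldots,n\})\big)$. Hence
$$|M_i-M_{i-1}|\le\delta^{-C}+C\big(\log\|g_i\|+\EE\log\|g_i\|\big).$$
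Now use \eqref{eq:moment} and the orthogonality of martingale differences.
\end{proof}

\subsection{Information Gained on a Block}\label{S:info}

We write $\Info(\cdot\,;\cdot)$ for mutual information. Given a number $B_1$, say that a root $\beta\in\Delta$ is \emph{open} on an interval $J$ if
$$\beta(\bk(J))\ge B_1\sqrt{|J|}.$$

\begin{lemma}\label{lem:info}
There is a choice of $B_1$, with $8|\Delta|B\le B_1\le\delta^{-C}$, for which the following holds. Let $J$ be the union of consecutive non-empty intervals $J_1,\{t_1\},\ldots,J_q,\{t_q\}$, and let $\Theta\subset\Delta$ be non-empty. Suppose that on $p$ of the blocks $J_l$, every root outside $\Theta$ is open. Then
$$
\max_{\beta\in\Theta}\beta(\bk(J))\ge\frac p{B_1}-B_1.
$$
\end{lemma}

\begin{proof}
Fix $\alpha\in\Theta$. Write $\rho=\rho_\alpha$, $V'=V_\alpha^\Theta$, $m=\dim V'$ and $\pi=\pi_{V'}$, and let $h$ be the corresponding corner map. Let $Z$ be a standard Gaussian vector in $V_\alpha$, independent of the matrices, and put
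$$
\Xi=[\pi\rho(g_J)Z]\in\Proj(V').
$$
We estimate $\Info=\Info((g_i)_{i\in J};\Xi)$ from both sides.

For $F\in G$, write $F^T=k^T\exp(\sigma(F^T))u$ with $k\in K$. Since the last two factors preserve $V'$,
\begin{equation}\label{eq:factor}
\pi\rho(F)=M_F\,\pi\rho(k),\qquad\text{where }M_F=\Big(\rho\big(\exp(\sigma(F^T))u\big)\big|_{V'}\Big)^T.
\end{equation}
The map $M_F$ is invertible and $\|M_F\|\le\|\rho(F)\|$. Moreover $\log\det M_F=\sum_\chi\chi(\sigma(F^T))$, the sum being over the weights of $V'$ with multiplicity.

\textsl{Step 1: Upper bound.} By \eqref{eq:factor} with $F=g_J$, the law of $\Xi$ given the matrices is the image of the uniform measure on $\Proj(V')$ under $M_F$. Its density at $[M_Fv]$, for a unit vector $v$, is $|M_Fv|^m/\det M_F$. Mutual information is at most the mean relative entropy of the conditional laws with respect to any fixed measure. Using the uniform measure and Lemma \ref{lem:glue}(2), we get
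\begin{equation}\label{eq:upper}
\begin{split}
\Info&\le\EE\big(m\log\|M_F\|-\log\det M_F\big)\\
&\le\sum_\chi(\chi_\alpha-\chi)(\bk(J))+CB\le C\max_{\beta\in\Theta}\beta(\bk(J))+CB.
\end{split}
\end{equation}

\textsl{Step 2: Reduction to one block.} Reveal the pieces $J_l\cup\{t_l\}$ from the last to the first. By the chain rule, $\Info$ is the sum over $l$ of the information between the $l$th piece and $\Xi$, given the later pieces. Every term is non-negative.

Fix $l$ and fix the later matrices, with product $F$. Put $R=g_{J_l}$ and $g=g_{t_l}$, and let $Y$ be the image of $Z$ under the earlier matrices. Then $g$, $R$ and $Y$ are independent. By \eqref{eq:factor}, $\Xi$ is the image under a fixed bijection of
$$
\Xi'=[\pi\rho(kgR)Y],
$$
for a fixed $k\in K$. Let $\nu_{g,R}$ be the law of $\Xi'$ given $(g,R)$, and let $g'$ be an independent copy of $g$. By the chain rule, Pinsker's inequality and the triangle inequality, the $l$th term is at least
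\begin{equation}\label{eq:pinsker}
\Info(g;\Xi'\mid R)\ge\tfrac12\big(\EE\,\TV(\nu_{g,R},\nu_{g',R})\big)^2.
\end{equation}

\textsl{Step 3: Lower bound.} Suppose that every root outside $\Theta$ is open on $J_l$. Write $R=k_1\exp(\kappa(R))k_2$ and $y=k_1^{-1}RY/|RY|$. Every weight of $V_\alpha$ outside $V'$ involves a root outside $\Theta$, so $|y-\pi y|\le\tau$, where
$$
\tau=\min\Big\{1,\ \exp\Big(-\min_{\beta\notin\Theta}\beta(\kappa(R))\Big)\frac{\|\rho(R)\|\,|Y|}{|RY|}\Big\}.
$$
If $\Theta=\Delta$ we take $\tau=0$. Let $t=B_1\sqrt{|J_l|}\ge B_1$. By Lemma \ref{lem:glue}(4) and Chebyshev's inequality, the minimum in the exponent is at least $t/2$, except with probability $CB^2/B_1^2$. By Lemma \ref{lem:glue}(1) and Markov's inequality, the last fraction is at most $e^{t/4}$, except with probability $4B/B_1$. Hence
\begin{equation}\label{eq:tau}
\EE\,\tau\le CB/B_1.
\end{equation}

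Fix $R$, and let $\theta$ be the conditional law of $[\pi y]$. Put $\hat g=kgk_1$ and $\hat g'=kg'k_1$; these are independent and $\delta$-dense. Apply Proposition \ref{prop:move} to them and to $\theta$, and call its constant $C_1$. On the event provided by that proposition,
$$
\pi\rho(\hat g)y=h(\hat g)\pi y+\pi\rho(\hat g)(y-\pi y),
$$
where the first term has norm at least $\delta^{C_1}|\pi y|$ and the second at most $\delta^{-C}\tau$. So $\dd(\Xi',h(\hat g)[\pi y])\le\delta^{-C}\tau$, and
$$\Was(\nu_{g,R},h(\hat g)\theta)\le\delta^{-C}\,\EE(\tau\mid R).$$
The same holds for $g'$. Therefore, with conditional probability at least $\delta^{C_1}$,
$$
\TV(\nu_{g,R},\nu_{g',R})\ge\Was(\nu_{g,R},\nu_{g',R})\ge\delta^{C_1}-2\delta^{-C}\,\EE(\tau\mid R).
$$
Now average over $R$. None of these constants depends on $B_1$. If $B_1$ is a large enough power of $1/\delta$, then \eqref{eq:tau} gives $\EE\,\TV(\nu_{g,R},\nu_{g',R})\ge\frac12\delta^{2C_1}$.

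By \eqref{eq:pinsker}, $\Info\ge\frac18p\,\delta^{4C_1}$. Comparing this with \eqref{eq:upper}, and enlarging $B_1$ if necessary, proves the lemma.
\end{proof}

\subsection{Bookkeeping}\label{S:book}

\begin{proposition}\label{prop:book}
There is an integer $T\le\delta^{-C}$ such that every root is open on every interval of length $T$.
\end{proposition}

\begin{proof}
Let $r=|\Delta|$. For $0\le s\le r$ we construct $T_s\le\delta^{-C}$ such that at least $s$ roots are open on every interval of length $T_s$. Which roots these are may depend on the interval. Take $T_0=1$.

Given $T_s$ with $s<r$, put
$$
q=\lceil16B_1^4(T_s+1)\rceil,\qquad T_{s+1}=q(T_s+1).
$$
Then $B_1\sqrt{T_{s+1}}\le q/(4B_1)$. Let $J$ have length $T_{s+1}$. Divide it into $q$ blocks $J_l$ of length $T_s$, each followed by one transition index. Let $S$ be the set of roots that are open on at least $q/(2r)$ of the blocks.

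Simple roots are non-negative on $\mathfrak a^+$. So for $\beta\in S$, Lemma \ref{lem:glue}(3) gives
$$
\beta(\bk(J))\ge\frac q{2r}B_1-2qB\ge2qB\ge\frac q{4B_1}.
$$
Hence every root in $S$ is open on $J$. If $|S|>s$, we are done.

Suppose that $|S|\le s$. On at least $q/2$ of the blocks, all open roots lie in $S$. Each of these blocks has at least $s$ open roots. So $|S|=s$, and on these blocks every root of $S$ is open. Apply Lemma \ref{lem:info} with $\Theta=\Delta\setminus S$. It gives a root $\beta\notin S$ with
$$
\beta(\bk(J))\ge\frac q{2B_1}-B_1\ge\frac q{4B_1}.
$$
Thus $s+1$ roots are open on $J$. Finally $T_{s+1}\le CB_1^4T_s^2$, so $T=T_r\le\delta^{-C}$.
\end{proof}

\section{Concrete Noise}

We now verify the density hypothesis in the cases of interest. Let $k=\dim\mathcal P_D$. Call a subset of $G$ \emph{determining} if no non-zero element of $\mathcal P_D$ vanishes on it.

\subsection{Zariski Dense Semigroups}

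\begin{lemma}\label{lem:growth}
\begin{enumerate}
\item If $S\subset G$ generates a Zariski dense semigroup, then $S^k$ is determining.
\item If $S_i^{-1}S_i$ generates a Zariski dense subgroup for each $i$, then $S_k\cdots S_1$ is determining.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\langle S\rangle\subset\mathcal P_D^*$ be the span of the evaluations at the points of $S$. So $S$ is determining if and only if $\langle S\rangle=\mathcal P_D^*$. The group $G$ acts on $\mathcal P_D^*$ by left and by right translations, and $\langle S'S\rangle=\sum_{g\in S'}g\langle S\rangle$. If $S$ is non-empty and $\langle S\rangle$ is left invariant under a Zariski dense subgroup, then it is invariant under $G$. It then contains every evaluation, so $S$ is determining.

For (2), suppose that multiplying by $S_{i+1}$ does not increase the dimension of $\langle S_i\cdots S_1\rangle$. Then all translates of this space by elements of $S_{i+1}$ coincide, so it is invariant under $S_{i+1}^{-1}S_{i+1}$. Thus the dimension increases at each step until it equals $k$.

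For (1), choose $i\le k$ with $\dim\langle S^{i+1}\rangle=\dim\langle S^i\rangle$. Then $\langle S^{i+1}\rangle=\langle S^i\rangle s$ for $s\in S$. Multiplying on the left by $S$ repeatedly, we see that the dimension never increases again. So $w\langle S^i\rangle=\langle S^{i+l}\rangle$ for every $w\in S^l$. In particular $\langle S^i\rangle$ is invariant under $(ab)^{-1}ba$ for all $a,b$ in the semigroup, and hence for all $a,b\in G$. The commutator subgroup of $G$ is Zariski dense, so $S^i$ and $S^k$ are determining.
\end{proof}

Suppose $\mu$ has a finite second logarithmic moment and its support generates a Zariski dense semigroup. By (1) and compactness of the unit sphere of $\mathcal P_D$, the law $\mu^{*k}$ is $\delta$-dense for some $\delta>0$. So Theorem \ref{mt:G} contains the classical simplicity theorem for such measures.

To estimate $\delta$ in families, we use the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}. It states that if $f$ and $f_1$ are continuous semi-algebraic functions on a compact semi-algebraic set, and $f_1$ vanishes wherever $f$ does, then $|f|\ge c|f_1|^C$ for some $c,C>0$.

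\subsection{Transfer Matrices}

The next lemma is a time-dependent form of a computation in \cite{GM}.

\begin{lemma}\label{lem:sp}
Assign two distinct potential values to each site of three consecutive slices of the strip. Let $S$ be the set of the resulting products $T_3T_2T_1$. Then $S^{-1}S$ generates a Zariski dense subgroup of $Sp(2L,\RR)$.
\end{lemma}

\begin{proof}
Fix one of the two values at each site, and let $w$ be the corresponding product. The values $\psi_n(i)$ of a solution of the eigenvalue equation are linear functions of the initial data $(\psi_1,\psi_0)$. Identify the Lie algebra of $Sp(2L,\RR)$ with the quadratic forms under the Poisson bracket.

Changing the value at the single site $(n,i)$ multiplies $w$ on the right by a non-trivial transvection, whose Hamiltonian is a multiple of $\psi_n(i)^2$. The powers of a transvection are Zariski dense in its one-parameter group. So the Lie algebra $\mathfrak h$ of the Zariski closure contains $\psi_n(i)^2$ for $n=1,2,3$ and all $i$.

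The functions $\psi_1(i)$ and $\psi_2(i)$ span the dual of $\RR^{2L}$. The brackets $\{\psi_1(i),\psi_2(i)\}$, $\{\psi_2(i),\psi_3(i)\}$ and $\{\psi_3(i),\psi_1(i\pm1)\}$ are non-zero. So our $3L$ functions can be ordered so that each, after the first, has non-zero bracket with an earlier one.

Suppose that $\mathfrak h$ contains $u^2$ and all products of two elements of a subspace $U$, and that $\{u,v\}\ne0$ for some $v\in U$. The identity
$$\{u^2,vv'\}=2u\big(\{u,v\}v'+\{u,v'\}v\big)$$
shows first that $uv\in\mathfrak h$, and then that $uv'\in\mathfrak h$ for all $v'\in U$. By induction, $\mathfrak h$ contains every quadratic form.
\end{proof}

\subsection{Additive Noise}\label{S:additive}

Let $g=A+\ep\Xi$, where $\|A\|\le1$, $0<\ep<1$, and the entries of $\Xi$ are independent and uniform on $[-1,1]$. Then $\|g\|\le1+d$. Considering the distance from each column to the span of the others gives $\PP(s_d(g)\le t)\le Ct/\ep$. Hence $\EE(\log\cond g)^2\le C\log^2(2/\ep)$.

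Let $Q$ be homogeneous of degree $D$, with maximum modulus $1$ on the unit ball. Equivalence of norms on polynomials gives $\EE|Q(g)|\ge c\,\ep^D$. The event $\{\cond g>1/\delta\}$ has probability at most $C\delta/\ep$. So the law of $g$ is $(D,\delta)$-dense with $\delta=c\,\ep^{D+2}$, and Theorem \ref{mt:GL} applies to the model of \cite{AFGQ} in every dimension.

\section{Proofs of Main Theorems}

\begin{proof}[Proof of Theorem \ref{mt:G}]
Let $T$ be as in Proposition \ref{prop:book}. Divide $\{1,\ldots,n\}$ into $\lfloor n/T\rfloor$ intervals of length $T$ and a remainder. By Lemma \ref{lem:glue}(3),
$$
\alpha\big(\bk(\{1,\ldots,n\})\big)\ge\lfloor n/T\rfloor(B_1-B)\ge n/T-1.
$$
This is the bound in expectation.

Write $X_n=\alpha(\kappa(g_n\cdots g_1))$. By Lemma \ref{lem:glue}(4), $\sum_i i^{-4}\,\EE|X_{i^2}-\EE X_{i^2}|^2<\infty$. So $X_{i^2}-\EE X_{i^2}=o(i^2)$ almost surely. For $i^2\le n\le(i+1)^2$, \eqref{eq:chi} gives
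$$
|X_n-X_{i^2}|\le CZ_i,\qquad\text{where }Z_i=\sum_{i^2<l\le(i+1)^2}\log\|g_l\|.
$$
By \eqref{eq:moment}, $\sum_ii^{-4}\,\EE Z_i^2<\infty$, so $Z_i=o(i^2)$ almost surely. Hence $\liminf X_n/n\ge1/T$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt:GL}]
Let $G=PGL_d(\RR)$, acting on $d\times d$ matrices by conjugation. The image of $g$ has norm $\cond(g)$, and the simple roots evaluated on its Cartan projection are the numbers $\log(s_j(g)/s_{j+1}(g))$. Let $D'$ be the degree that Theorem \ref{mt:G} provides for $G$, and put $D=dD'$.

An element of $\mathcal P_{D'}$ has the form $Q(g)/(\det g)^{D'}$, with $Q$ homogeneous of degree $D$. Its absolute value is at least $|Q(g/\|g\|)|$, and its norm is at most $C\max_{\|M\|\le1}|Q(M)|$. So a $(D,\delta)$-dense law on $GL_d(\RR)$ projects to a law that is $(D',c\delta)$-dense in $G$. Now apply Theorem \ref{mt:G}.
\end{proof}

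\begin{proof}[Proof of Theorem \ref{mt:finite}]
For $a=(a_1,\ldots,a_r)$, let
$$
f(a)=\min_{Q\in\mathcal P_D,\ \|Q\|=1}\ \max_w|Q(w)|,
$$
where $w$ runs over the words of length $k$ in the $a_i$. Each word has probability at least $p^k$, and norm at most $R^k$ if all $\|a_i\|\le R$. So $\mu^{*k}$ is $(D,\delta)$-dense in $G$ with $\delta=\min\{p^kf(a),(2R)^{-2k}\}$. Its Lyapunov vector is $k\lambda$. By Theorem \ref{mt:G}, it remains to bound $f(a)$ from below.

The function $f$ is continuous and semi-algebraic on the compact set of tuples in $G^r$ with norms at most $R$. By Lemma \ref{lem:growth}(1), its zero set lies in $\mathcal Z$. Apply the \L ojasiewicz inequality with $f_1$ equal to the distance to that zero set. This gives $f(a)\ge c\dist(a,\mathcal Z)^C$, and (1) follows.

For (2), take $R=dH$ and fix a basis of $\mathcal P_D$ consisting of monomials. By Lemma \ref{lem:growth}(1), there are $k$ words of length $k$ at which the matrix of values of this basis is invertible. Its entries are rational, with numerators and denominators at most $H^C$. So its determinant is at least $H^{-C}$ in absolute value, and its inverse has norm at most $H^C$. Hence $f(a)\ge H^{-C}$.
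\end{proof}

\begin{proof}[Proof of Theorem \ref{mt:strip}]
Take $G=Sp(2L,\RR)$, and absorb $E$ into the potential. All potential values then lie in a fixed compact interval. Consider $3k$ consecutive slices, and give each site $s$ two values $u_s,u_s'$ in that interval. Let
$$
f(u,u')=\min_{\|Q\|=1}\max_w|Q(w)|,
$$
where $w$ runs over the products of $3k$ transfer matrices obtained by choosing one value at each site. The function $f$ is continuous and semi-algebraic. By Lemmas \ref{lem:sp} and \ref{lem:growth}(2), it is positive when $u_s\ne u_s'$ for all $s$. The \L ojasiewicz inequality gives $f(u,u')\ge c\prod_s|u_s-u_s'|^C$.

The random potential can be sampled by drawing two independent copies $u,u'$ and tossing a fair coin at each site to choose between them. Since $\xi$ is non-constant, with probability at least $c$ we have $|u_s-u_s'|\ge c\,\ep$ at every site. So the product $w$ of any $3k$ consecutive transfer matrices satisfies $\EE|Q(w)|\ge c\,\ep^C\|Q\|$ for all $Q\in\mathcal P_D$. Its norm is bounded by a constant, so its law is $(D,c\,\ep^C)$-dense in $G$.

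Apply Theorem \ref{mt:G} to the successive products of $3k$ matrices. The conclusion extends from multiples of $3k$ to all $n$, because the $T_n^{\pm1}$ are bounded. The simple roots of $Sp(2L,\RR)$ correspond to the ratios $s_j/s_{j+1}$ with $j\le L$. The remaining ratios, and the last assertion of the theorem, follow from $s_{2L+1-j}=1/s_j$.
\end{proof}

\end{document}
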